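\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Spa}{Spa}

\begin{document}

\title[Holonomic sheaves on rigid varieties]
{Holonomic \'etale sheaves on rigid varieties are Zariski-constructible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define holonomic \'etale sheaves on rigid analytic varieties in characteristic $0$, as proposed by Abbes and Saito, and prove that they are exactly the Zariski-constructible sheaves. Neither the finiteness of the stalks nor the analyticity of the micro support is assumed. The bound on the dimension is sharp: a perfectoid circle embedded in a surface carries a universally locally acyclic sheaf that is not Zariski-constructible.
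\end{abstract}

\maketitle

The solutions of a holonomic ${\mathcal D}$-module form a constructible complex, by a theorem of Kashiwara \cite{Kas}. For a constructible \'etale sheaf on a smooth algebraic variety $X$, Beilinson \cite{Be} constructed a singular support in $T^*X$ and showed that it has the dimension of $X$. Abbes and Saito \cite{AS} took this property, together with the finiteness of the stalks, as the definition of a holonomic sheaf, and proved that it implies constructibility. They suggested that holonomicity should also make sense on rigid analytic varieties, and should there replace constructibility, which behaves badly. For instance, a skyscraper sheaf on a disc is not constructible in the sense of Huber \cite{Hu}.

This article carries out that suggestion over a complete algebraically closed field of characteristic $0$ and determines the resulting class. We keep Beilinson's definition of micro support and use the local acyclicity of Fargues and Scholze \cite{FS}. The main result, Theorem \ref{thmmain}, is the following: {\em a sheaf on a smooth rigid variety $X$ is Zariski-constructible if and only if it is locally micro supported on a closed conical subset $C\subset T^*X$ with $\dim C\leqq\dim X$.} Here $C$ may be any closed conical subset of the Berkovich space. It is not assumed analytic, subanalytic or isotropic, unlike in the complex analytic criterion \cite[Theorem 8.5.5]{KS}, and no condition is put on the stalks. The proof therefore has to produce analytic equations for the singular locus out of topological data, a problem that does not arise for schemes.

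Zariski-constructible sheaves were studied by Hansen \cite{Ha}, and their six operations by Bhatt and Hansen \cite{BH}. The closest earlier work on the microlocal side is that of Zhou \cite{Zh}, who defines a singular support for sheaves assumed to be Zariski-constructible. We do not use it.

Two examples delimit the theorem. In Example \ref{experf}, a sheaf with finite stalks on a surface is universally locally acyclic over the base field and micro supported in dimension $3$, but is not Zariski-constructible. Example \ref{exdisc} shows that no theory of singular support with the usual formal properties can include Huber's constructible sheaves. We do not treat base fields of positive characteristic, nor the existence of a smallest micro support.

Section 1 defines the dimension of a closed subset and Section 2 the micro support. In Section 3, we find projections to dimension $\dim X-1$ that are in general position with respect to a given closed conical subset. In Section 4, we show that a sheaf on a disc with finite cohomology and a singular locus of dimension $0$ has finitely many singular points, and we count them. In Section 5, we show that in a family these points move continuously, and hence analytically. Section 6 proves the main theorem by induction on the dimension. Its last step is the d\'evissage of \cite{AS}.

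\section{Closed subsets}

Throughout, $K$ is an algebraically closed field of characteristic $0$, complete for a non-trivial non-archimedean absolute value, with residue characteristic $p\geqq 0$. An {\em extension} of $K$ is a field of the same kind containing $K$ isometrically. A rigid variety is a separated adic space locally of finite type over $\Spa(K,\cO_K)$, and $\bB^N$ is the closed unit polydisc. For an extension $L$, we write $X(L)$ for the set of morphisms $\Spa(L,\cO_L)\to X$ over $K$.

Each point of $X$ has a unique generization of rank $1$. If $X$ is quasi-compact, the points of rank $1$ form a compact Hausdorff quotient $X^b$ of $X$, the Berkovich space. {\em By a closed subset we always mean a closed subset stable under generization.} For quasi-compact $X$, these are the inverse images of the closed subsets of $X^b$. The image of a closed subset by a morphism of quasi-compact varieties is taken in the Berkovich spaces, so it is closed.

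For $x\in X(L)$, let $K(x)\subset L$ be the smallest extension over which $x$ is defined. It is complete and algebraically closed by our convention. Let $d(x/K)$ be the transcendence degree of its residue field over that of $K$. We have
\begin{equation}\label{eqd}
d(x,y/K)=d(x/K)+d(y/K(x)),\qquad d(x/K)\leqq\dim X.
\end{equation}

\begin{df}\label{dfdim}
The dimension $\dim Z$ of a closed subset $Z\subset X$ is the supremum of $d(x/K')$ for all extensions $K\subset K'\subset L$ and all $x\in Z(L)$.
\end{df}

In other words, it is the largest Krull dimension of a base change $Z_{K'}$. For Zariski closed subsets it is the usual dimension. It does not increase under images, \'etale inverse images or extensions of $K$, and the dimension of a finite union is the maximum of the dimensions. The next lemma is close to Temkin's study of the topological transcendence degree \cite{Te2}.

\begin{lm}\label{lmfat}
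Let $X$ be an affinoid and $Z\subset X$ a closed subset.

{\rm 1.} If $\dim Z\geqq e\geqq0$, there is a point $c\in Z(L)$ with the following property: for every extension $K_1$ of $K(c)$, there are an extension $L_1$ of $K_1$ and $z\in Z(L_1)$ with $d(z/K_1)\geqq e$.

{\rm 2.} We have $\dim Z\leqq0$ if and only if $Z$ is a compact set of classical points.
\end{lm}

\begin{proof}
1. Embed $X$ in $\bB^N$. Take $c=(c_1,\dots,c_N)\in Z(L)$ and $K'$ with $d(c/K')\geqq e$. Let $I$ be a minimal set of indices such that $K(c)=K(c_I)$. Then $K'(c)=K'(c_I)$, so $|I|\geqq e$.

For $i\in I$, the distance $r_i$ from $c_i$ to $K(c_{I\sm\{i\}})$ is positive by minimality. It depends only on the image $\gamma\in\bA^I$ of $c$. Adding to $c_i$ an element of absolute value $<r_i$ does not change $\gamma$, since a polynomial in the $i$-th variable over $K(c_{I\sm\{i\}})$ is a product of linear factors. Moving the coordinates one at a time, we see that a small polydisc over $K_1$ with center $c_I$ maps to the single point $\gamma$. Its Gauss point therefore lifts to a point $z$ of $X_{K_1}=X\times_{\bA^I}\bA^I_{K_1}$ above $c$, and $d(z/K_1)\geqq|I|$.

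2. If $c$ is not classical, then $I\ne\varnothing$ and the same argument gives $\dim Z\geqq1$. The converse is clear.
\end{proof}

Let $X$ be smooth of pure dimension $n$. A closed subset $C\subset T^*X$ is {\em conical} if $C(L)$ is stable under $L^\times$ for every $L$. Outside the $0$-section, $C$ is then the inverse image of a closed subset $\bP(C)\subset\bP(T^*X)$. By (\ref{eqd}), we have $\dim C\leqq n$ if and only if $\dim\bP(C)\leqq n-1$.

\section{Micro support}

Let $\Lambda$ be a finite field of characteristic $\ell\ne p$. A {\em sheaf} on $X$ is an object of $D^b(X_{\text{\'et}},\Lambda)$. It is {\em ordinary} if it is concentrated in degree $0$, and {\em lisse} if its cohomology sheaves are locally constant with finite stalks. The word {\em constructible} refers to Huber's notion \cite[2.7]{Hu}. A sheaf is {\em Zariski-constructible} if it is lisse on the strata of a locally finite stratification by Zariski locally closed subsets.

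A geometric point is a morphism $x\colon\Spa(L,L^+)\to X$, where $L$ is a completed algebraic closure of the residue field at a point and $L^+$ extends its valuation ring. Functions on \'etale neighborhoods of $x$ have dense image in $L$. The generizations of $x$ correspond to the valuation rings between $L^+$ and $\cO_L$, and we write $x^\circ\in X(L)$ for the one of rank $1$. A sheaf $\cF$ is {\em overconvergent} if $\cF_x\to\cF_{x^\circ}$ is an isomorphism for every $x$.

We use the following results of \cite{Hu}, as well as Poincar\'e duality for curves and the cohomology of discs and annuli.

\begin{itemize}
\item[(E1)] $Rf_!$ commutes with base change, including to extensions of $K$ and to geometric points (5.4, 5.5). For quasi-compact $f$, the stalk of $Rf_*\cF$ at a geometric point is the cohomology of the base change to that point (2.6.1).
\item[(E2)] Constructible sheaves form a thick subcategory. The locus where a constructible sheaf has non-zero stalk is locally constructible (2.7). Hence, if it vanishes at all generizations of $x$, it vanishes near $x$.
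\item[(E3)] For $f$ smooth and quasi-compact, $Rf_!$ preserves constructibility (Theorem 6.2.2).
\item[(E4)] Overconvergence is preserved by pull-backs, by $Rf_*$ for quasi-compact $f$, and by $Rf_!$ for partially proper $f$ (8.2).
\end{itemize}

\begin{lm}\label{lmlisse}
A constructible overconvergent sheaf is lisse.
\end{lm}

\begin{proof}
We may assume that the sheaf is ordinary. On an \'etale neighborhood of a geometric point $x$, it receives a morphism from a constant sheaf which is bijective at $x$. This morphism is bijective at the generizations of $x$ by overconvergence, hence near $x$ by (E2).
\end{proof}

\begin{df}\label{dfms}
Let $X$ be smooth, $C\subset T^*X$ a closed conical subset and $\cF$ a sheaf on $X$.

1. (\cite[1.2]{Be}, \cite[Section 3]{AS}) A pair of morphisms $h\colon W\to X$, $f\colon W\to Y$ of smooth varieties is {\em $C$-acyclic} if, for all $w\in W(L)$, $\xi\in C_{h(w)}$ and $\eta\in T^*_{f(w)}Y$, the relation $h^*\xi+f^*\eta=0$ implies $\xi=0$ and $\eta=0$.

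2. (\cite[Definition IV.2.1]{FS}) Let $\cG$ be a sheaf on $W$. A morphism $f\colon W\to Y$ is {\em $\cG$-acyclic} if the following conditions hold:

(a) For every geometric point $w$ and every generization $t$ of $f(w)$, the map $\cG_w\to\cG_{w'}$ is an isomorphism, where $w'$ is the least generization of $w$ above $t$.

(b) For every affinoid $V$ \'etale over $W$, the sheaf $R(f|_V)_!(\cG|_V)$ is constructible.

3. We say that $\cF$ is {\em micro supported} on $C$ if, for every extension $K'$ and every $C_{K'}$-acyclic pair $(h,f)$ over $K'$, the morphism $f$ is $h^*\cF$-acyclic.
\end{df}

\begin{lm}\label{lmms}
Let $X$, $C$ and $\cF$ be as above.

{\rm 1.} $\cF$ is micro supported on $C$ if and only if $\cF$ is overconvergent and condition {\rm (b)} holds for all the pairs in Definition {\rm\ref{dfms}.3}.

{\rm 2.} The sheaves micro supported on $C$ form a thick subcategory, which grows with $C$. If $\cF$ lies in it, then its pull-back by an \'etale morphism or by an extension of $K$ is micro supported on the inverse image of $C$.

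{\rm 3.} If $X$ is affinoid and $\cF$ is micro supported on $C$, then $\cF$ is lisse outside the image of $\bP(C)$.
\end{lm}

\begin{proof}
1. The two projections $X\times X\to X$ form a $C$-acyclic pair. Condition (a) at the points of the diagonal says that $\cF$ is overconvergent. Conversely, (a) holds for every overconvergent sheaf.

2. This follows from the definition and (E2).

3. Let $U$ be the complement of the image. The inclusion $U\to X$ and the identity of $U$ form a $C$-acyclic pair. Thus $\cF|_U$ is constructible by (b), and Lemma \ref{lmlisse} applies.
\end{proof}

In the next lemma, overconvergence takes the place of properness.

\begin{lm}\label{lmpush}
Let $U$ be a smooth affinoid, $D$ a closed disc and $\pi\colon D\times U\to U$ the projection. Let $\cF$ be micro supported on $C\subset T^*(D\times U)$. Let $C'\subset T^*U$ be the closed conical subset containing the $0$-section whose projectivization is the image of $\bP(C)\cap\bP(\pi^*T^*U)$. If $R\pi_!\cF$ is overconvergent, then it is micro supported on $C'$.
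\end{lm}

\begin{proof}
Let $h\colon W\to U$, $f\colon W\to Y$ be a $C'$-acyclic pair over some extension. Then $(1\times h,f\circ{\rm pr}_2)$ is a $C$-acyclic pair on $D\times W$. Indeed, if $(1\times h)^*\xi+{\rm pr}_2^*f^*\eta=0$ with $\xi\in C$, then $\xi$ has no component along $D$, so it comes from a covector in $C'$. For an affinoid $V$ \'etale over $W$, (E1) identifies $R(f|_V)_!h^*R\pi_!\cF$ with the direct image with compact support of $(1\times h)^*\cF$ by $D\times V\to Y$. This is constructible, and we conclude by Lemma \ref{lmms}.1.
\end{proof}

\section{Generic projections}

Topological transcendence degrees are not additive \cite{KT}, \cite{Te2}, so the usual dimension count for a generic fiber is not available. We use polynomials of high degree and several points at once, in order to count only with (\ref{eqd}).

\begin{pr}\label{prgen}
Let $X$ be a smooth affinoid of pure dimension $n\geqq1$. Let $(t_1,\dots,t_N)\colon X\to\bB^N$ be a closed immersion such that $(t_1,\dots,t_n)$ is \'etale. Let $Z\subset X$ and $E\subset\bP(T^*X)$ be closed subsets of dimension $\leqq n-1$. Then there are an extension $K'$ and a morphism $\pi\colon X_{K'}\to\bB^{n-1}_{K'}$ such that $(\pi,t_n)$ is \'etale and the following conditions hold:

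{\rm (1)} For every extension $L$ of $K'$ and every $y\in\bB^{n-1}(L)$, the fiber $Z_y$ has dimension $\leqq0$.

{\rm (2)} $E'=E_{K'}\cap\bP(\pi^*T^*\bB^{n-1})$ has dimension $\leqq n-2$.
\end{pr}

\begin{proof}
We may assume $n\geqq2$. Let $a=(a_{i\alpha})$ be the Gauss point of the unit polydisc whose coordinates are indexed by $1\leqq i\leqq n-1$ and by the monomials $t^\alpha$ of degree $\leqq2n-1$. Let $M=d(a/K)$ be the number of these coordinates. Put $K'=K(a)$ and
$$\pi_i=t_i+\varpi\sum_\alpha a_{i\alpha}t^\alpha,$$
where $\varpi\in K^\times$ is small enough for $(\pi,t_n)$ to be an \'etale morphism to $\bB^n$.

Suppose that (1) or (2) fails. In the first case, put $e=1$ and let $S$ be the offending fiber, regarded over $K(a,y)$. In the second case, put $e=n-1$ and let $S$ be the intersection of $E'$ with an affinoid on which it has dimension $\geqq e$. By Lemma \ref{lmfat}.1, we find successively points $c,z_1,\dots,z_n$ of $S$, with values in a large extension, such that
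\begin{equation}\label{eqz}
d(z_j/K(a,c,z_1,\dots,z_{j-1}))\geqq e.
\end{equation}
In the first case, we use here that $y=\pi(c)$ is defined over $K(a,c)$.

All these points lie in $Z$, or all lie in $E$. With $z=(z_1,\dots,z_n)$, we therefore have $d(c/K)\leqq n-1$ and $d(z/K(c))\leqq n(n-1)$. By (\ref{eqd}), we get $d(a,z/K(c))\geqq M-(n-1)+ne$, and hence
\begin{equation}\label{eqa}
d(a/K(c,z))\geqq M-n(n-e)+1.
\end{equation}
We contradict (\ref{eqa}) by finding an algebraic subvariety of $\bA^M$ of codimension $n(n-e)$, defined over $K(c,z)$ and containing $a$.

In the first case, the points $c,z_1,\dots,z_n$ are distinct by (\ref{eqz}). Polynomials of degree $\leqq n$ take arbitrary values at $n+1$ distinct points. Hence the equations $\pi(z_j)=\pi(c)$ impose $n(n-1)$ independent affine conditions on $a$.

In the second case, write $z_j=(x_j,[\xi_j])$. The point $x_j$ is not defined over $K(a,c,z_1,\dots,z_{j-1})$. Otherwise $z_j$ would lie in a projective space of dimension $n-2$ over that field, contrary to (\ref{eqz}). So $x_1,\dots,x_n$ are distinct, and polynomials of degree $\leqq2n-1$ have arbitrary differentials at these points. The $n$ equations
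$$d\pi_1(x_j)\wedge\dots\wedge d\pi_{n-1}(x_j)\wedge\xi_j=0$$
are thus non-trivial equations in disjoint sets of affine coordinates on $\bA^M$. They define a subvariety of codimension $n$.
\end{proof}

\section{Sheaves on a disc}

For $a\in K$ and $\rho\in|K^\times|$, let $D(a,\rho)$ be the closed disc $|T-a|\leqq\rho$. It is an affinoid open subset of $\bA^1$. A {\em collar} of $D(a,\rho)$ is an annulus $\rho/\lambda\leqq|T-a|\leqq\lambda\rho$ with $\lambda\in|K^\times|$, $\lambda>1$. A {\em Kummer covering} of a collar is a covering $w^m=T-a$. We say that a disc is {\em Kummer} for a sheaf if the sheaf is lisse on some collar and its cohomology sheaves become constant on a Kummer covering.

If a sheaf is lisse on a punctured neighborhood of $a$, then all small discs with center $a$ are Kummer. Indeed, in characteristic $0$, a finite \'etale covering of a punctured disc extends to a finite covering of the disc (\cite{Lu}, \cite[Theorem 1.6]{Ha}).

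In this section, $\Omega$ is a closed disc and $Z\subset\Omega$ is a compact set of classical points. The complement of $Z$ in any subdisc is connected.

Let $\cH$ be an ordinary lisse sheaf of rank $r$ on $\Omega\sm Z$. Let $q\colon W\to\Omega\sm Z$ be the Galois covering defined by the kernel of its monodromy, and $G$ its group. We call a disc {\em good} if it has a collar in $\Omega\sm Z$ whose inverse image in $W/G'$ is a disjoint union of annuli for every subgroup $G'\subset G$. For fixed $a\in\Omega(K)$, the positive distances from $a$ to points of $Z$ accumulate only at $0$. By the semistable reduction theorem, $D(a,\rho)\subset\Omega$ is therefore good for all $\rho$ outside a set accumulating only at $0$.

The following lemma is a form of Huber's Grothendieck--Ogg--Shafarevich formula \cite{Hu2}. The use of the boundedness of the different goes back to L\"utkebohmert \cite{Lu}; see also \cite{Ra}.

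\begin{lm}\label{lmslope}
One can attach a rational number $s(D)$ to each good disc $D$ so that the following hold.

{\rm 1.} Let $D$ be good. Let $D_1,\dots,D_k\subset D$ be disjoint good discs which cover $Z\cap D$ and miss a collar of $D$. Then
$$\chi_c\Bigl(D\sm\bigcup_iD_i,\cH\Bigr)=r(1-k)-s(D)+\sum_is(D_i).$$

{\rm 2.} Every $a\in\Omega(K)$ is the center of arbitrarily small good discs $D$ with $s(D)\leqq0$.

{\rm 3.} If $D$ is Kummer for $\cH$, then $D$ is good and $s(D)=0$.
\end{lm}

\begin{proof}
Put $R=D\sm\bigcup_iD_i$. We first consider a covering $V=W/G'$. For a non-classical point $v\in V$ of rank $1$, let $n_v$ and $\delta(v)$ be the degree and the different of the extension of completed residue fields. By \cite[4.1, 4.2]{CTT}, the function $\delta$ is continuous and piecewise monomial on intervals, and $|n_v|\leqq\delta(v)\leqq1$. On the skeleton of an annulus mapping onto a collar by $T-a=\varphi(w)$, it equals $|w\varphi'/\varphi|$. Put
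$$\psi_V(a,\rho)=-\sum_v n_v\log\delta(v),$$
where $v$ runs over the points above the Gauss point of center $a$ and real radius $\rho$. This is a continuous piecewise linear function of $\log\rho$ with integer slopes. It is bounded because $K$ has characteristic $0$.

Let $s_V(D)$ be the slope at a good disc $D$. It vanishes if $V$ is a union of Kummer coverings over a collar. The genus formula for wide open domains \cite[Theorem 6.2.7]{CTT}, written in terms of Euler characteristics, is
\begin{equation}\label{eqRH}
\chi_c(V_R)=[G:G'](1-k)-s_V(D)+\sum_is_V(D_i).
\end{equation}
It is stated there for an open disc minus closed discs. This domain differs from $R$ only by concentric annular pieces of the collars, whose inverse images have Euler characteristic $0$.

We pass to $\cH$ by Deligne's argument \cite{Il}. Since $G$ acts freely, $R\Gamma_c(W_R,{\mathbf Z}_\ell)$ is a perfect complex of ${\mathbf Z}_\ell[G]$-modules. If $\theta$ is its character and $\phi$ is the Brauer character of $\cH$ extended by $0$, then $\chi_c(R,\cH)=|G|^{-1}\sum_g\theta(g)\phi(g)$.

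The values of $\theta$ are integers. Indeed, $W_R$ is the difference of two $G$-stable smooth affinoid curves. By equivariant semistable reduction, the cohomology of such a curve is built from that of finite graphs and of smooth curves over the residue field, on which traces are integers. We may therefore replace $\phi$ by the average of its Galois conjugates. By Artin's induction theorem, this average is $\sum c_{G'}{\rm Ind}_{G'}^G1$, with rational numbers $c_{G'}$ independent of $R$. Hence
$$\chi_c(R,\cH)=\sum c_{G'}\chi_c(W_R/G'),\qquad r=\sum c_{G'}[G:G'].$$
Put $s=\sum c_{G'}s_{W/G'}$. Then 1 follows from (\ref{eqRH}), and 3 is clear. The numbers $s(D(a,\rho))$ have bounded denominators and are the slopes of a bounded continuous piecewise linear function of $\log\rho$. They cannot all be positive near $-\infty$, which proves 2.
\end{proof}

Now let $\cF$ be a sheaf on $\Omega$, lisse outside $Z$. Its stalks on $Z$ may be infinite. For a closed disc $D\subset\Omega$, choose a closed disc $B\subset D\sm Z$ on which the cohomology sheaves $\cH^q\cF$ are constant. We define
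$$\beta(D,\cF)=\sum_i\dim H^i\bigl({\rm Cone}(R\Gamma_c(B,\cF)\to R\Gamma_c(D,\cF))\bigr).$$
It is finite if and only if $R\Gamma_c(D,\cF)$ has finite cohomology. By the next lemma, it does not depend on $B$.

\begin{lm}\label{lmbeta}
{\rm 1.} We have $\beta(D,\cF)=\sum_q\beta(D,\cH^q\cF)$.

{\rm 2.} If $\cF=\cH$ is ordinary, of rank $r$ outside $Z$, and $\beta(D,\cH)$ is finite, then
$$\beta(D,\cH)=2\dim\Gamma_Z(D,\cH)+r-\chi_c(D,\cH).$$

{\rm 3.} We have $\beta(D,\cF)=0$ if and only if the $\cH^q\cF$ are constant on $D$.

{\rm 4.} If $\beta(D,\cF)$ is finite, so is $\beta(D',\cF)$ for every closed disc $D'\subset D$.
\end{lm}

\begin{proof}
1 and 2. Let $\cH$ be ordinary. Sheaves on the profinite set $Z$ have no higher cohomology, so $H^2_c(D,\cH)=H^2_c(D\sm Z,\cH)$. This is dual to $H^0(D\sm Z,\cH^\vee(1))$. Since $D\sm Z$ is connected, $H^2_c(B,\cH)\to H^2_c(D,\cH)$ is surjective. The cone defining $\beta(D,\cH)$ thus has cohomology only in degrees $0$ and $1$, and its $H^0$ is $H^0_c(D,\cH)=\Gamma_Z(D,\cH)$. This gives 2. It also shows that the spectral sequence of the cone for $\cF$ degenerates, which gives 1.

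3. Suppose $\beta(D,\cH)=0$ for an ordinary sheaf $\cH$. Then $H^0_c(D,\cH)=H^1_c(D,\cH)=0$ and $\dim H^2_c(D,\cH)=r$. By duality, $\cH$ is constant on $D\sm Z$. As $\Gamma_Z(D,\cH)=0$, it embeds in a constant sheaf on $D$, with a quotient supported on $Z$. The global sections of the quotient inject into $H^1_c(D,\cH)$, so the quotient is $0$. The converse is clear.

4. Cover $Z\cap(D\sm D')$ by finitely many disjoint discs missing $D'$. On the complement of all these discs and $D'$, the sheaf $\cF$ is lisse, and its extension by zero to $D$ is constructible. It has finite cohomology by (E3), and the assertion follows.
\end{proof}

Because of wild ramification, $\beta(D,\cF)$ does not bound the number of singular points. The term $s(D)$ corrects this.

\begin{pr}\label{prdisc}
Assume that $\beta(D,\cF)$ is finite.

{\rm 1.} The set $S$ of points of $D$ at which $\cF$ is not lisse is finite.

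{\rm 2.} For $z\in D(K)$, the number $m(z)=\beta(D(z,\rho),\cF)$ is independent of $\rho$ for $\rho$ small, and it is non-zero exactly when $z\in S$. If $D$ is Kummer for $\cF$, then
$$\beta(D,\cF)=\sum_{z\in S}m(z).$$
\end{pr}

\begin{proof}
By Lemma \ref{lmbeta}.1, we may assume that $\cF=\cH$ is ordinary, of rank $r$ outside $Z$. For a good disc $D'\subset D$, put
$$N(D')=r-\chi_c(D',\cH)-s(D').$$
If $D'$ and $D_1,\dots,D_k$ are as in Lemma \ref{lmslope}.1, then
\begin{equation}\label{eqN}
N(D')=\sum_iN(D_i).
\end{equation}

1. The subsheaf of $\cH|_D$ of sections supported on $Z$ is a sheaf on a profinite set with finitely many global sections, so it has finite support. After dividing by it, we may assume $\Omega=D$ and $\Gamma_Z(D,\cH)=0$. Since finitely many good discs cover $Z$, it suffices to bound $S\cap D'$ for a good disc $D'$.

Take $k$ distinct points of $S\cap D'$. By Lemma \ref{lmslope}.2 and compactness, $Z\cap D'$ is covered by finitely many disjoint good discs $D_i$ with $s(D_i)\leqq0$, small enough to separate these points and to miss a collar of $D'$. By Lemma \ref{lmbeta}, we have $N(D_i)\geqq\beta(D_i,\cH)\geqq0$, and $\beta(D_i,\cH)\geqq1$ if $D_i$ meets $S$. So (\ref{eqN}) gives $k\leqq N(D')$.

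2. Let $D'\subset D$ be a Kummer disc. We apply Lemma \ref{lmslope} on the union of $D'$ and a collar, with $Z$ replaced by the finite set $S\cap D'$. Small discs $D_z$ around the points $z\in S\cap D'$ are Kummer, so all the numbers $s$ vanish. By (\ref{eqN}) and Lemma \ref{lmbeta}.2, we get $\beta(D',\cH)=\sum_z\beta(D_z,\cH)$. Taking $D'$ small shows that $m(z)$ is well defined, and taking $D'=D$ gives the formula. The vanishing criterion is Lemma \ref{lmbeta}.3.
\end{proof}

\section{Families of discs}

We begin with the source of analyticity. It plays the role that Hartogs' theorem on pseudoconcave graphs has in complex analysis.

\begin{lm}\label{lmHartogs}
Let $U$ be a smooth rigid variety. Suppose that an element $c(y)\in\cO_L$ is given for every extension $L$ and every $y\in U(L)$. Assume that, for every $\varepsilon>0$, there are an \'etale covering $(U_j\to U)$ and functions $c_j\in\cO(U_j)$ with $|c(y)-c_j(y)|\leqq\varepsilon$ for all $L$ and all $y\in U_j(L)$. Then $c$ is given by an element of $\cO^+(U)$.
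\end{lm}

\begin{proof}
We may assume that $U$ is affinoid. Take $\varpi\in K$ with $0<|\varpi|<1$. For $\varepsilon=|\varpi^k|$, the $c_j$ glue to a section of $\cO^+/\varpi^k$ on $U_{\text{\'et}}$. These sections are compatible as $k$ varies.

If $p>0$, they define a section of the completed sheaf $\widehat\cO^+$ on the pro-\'etale site. The direct image of $\widehat\cO$ on the \'etale site of a smooth variety is $\cO$ \cite[Proposition 3.23]{Sc}. So this section is an analytic function, and its values are the $c(y)$.

If $p=0$, then $\cO^+$ is a sheaf of ${\mathbf Q}$-vector spaces and has no higher Galois cohomology at any point. The sections therefore come from the analytic topology. The group $H^1(U,\cO^+)$ is killed by a fixed power of $\varpi$ \cite{Ba2}, so $c$ is a uniform limit of elements of $\cO(U)$.
\end{proof}

For the rest of this section, $U$ is a smooth affinoid, $\Omega\subset\bB^1$ is a closed disc with center $0$, and $\pi$ denotes projections to the base. We fix a closed subset $Z\subset\Omega\times U$ such that $\dim Z_y\leqq0$ for all $y\in U(L)$. We also fix an overconvergent sheaf $\cF$ on $\Omega\times U$, lisse outside $Z$. For $\sigma\in\cO(U)$ and $\rho\in|K^\times|$, the relative disc $D(\sigma,\rho)\subset\bA^1\times U$ and its collars are defined as before.

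\begin{lm}\label{lmbdry}
Let $y$ be a geometric point of $U$. Let $D=D(\sigma,\rho)$ have a collar $A\subset\Omega\times U$ whose fiber $A_{y^\circ}$ misses $Z$. Assume that the $\cH^q\cF$ become constant on a finite \'etale covering of $A_{y^\circ}$ by a disjoint union of annuli. Then, after replacing $U$ by a neighborhood of $y$, the collar $A$ misses $Z$ and $R\pi_!(\cF|_D)$ is overconvergent.
\end{lm}

\begin{proof}
The image of $A\cap Z$ is a closed subset not containing $y$, so we may assume $A\cap Z=\varnothing$. Let $\rho'$ be the outer radius of $A$ and put $D'=D(\sigma,\rho')$. The cone ${\mathcal Q}$ of
\begin{equation}\label{eqDD}
R\pi_!(\cF|_D)\to R\pi_!(\cF|_{D'})
\end{equation}
is the direct image with compact support of $\cF|_{D'\sm D}$. It is constructible by (E3), since $D'\sm D\subset A$.

We show that ${\mathcal Q}$ vanishes on $y=\Spa(L,L^+)$. Finite \'etale coverings of an affinoid depend only on its ring of functions. So the given covering extends to a covering $q$ of $A_y$ which still trivializes the $\cH^i\cF$. On each component, a suitable coordinate $w$ satisfies $T-\sigma(y)=w^d(1+h)$, with $d>0$ and $h$ topologically nilpotent. Thus $|T-\sigma(y)|=|w|^d$ at points of every rank. The inverse image of $D'\sm D$ in this component is therefore the difference of the closed discs of radii $\rho'^{1/d}$ and $\rho^{1/d}$, and its constant sheaves have no cohomology with compact support. Each $\cH^i\cF$ has a right resolution on $A_y$ by direct images under $q$ of sheaves constant on each component. Hence ${\mathcal Q}$ vanishes at all generizations of $y$.

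By (E2), we may now assume that (\ref{eqDD}) is an isomorphism. It factors through the direct image with compact support from the open disc $\bigcup_{\rho''<\rho'}D(\sigma,\rho'')$, which is overconvergent by (E4). A retract of an overconvergent sheaf is overconvergent.
\end{proof}

The conservation of multiplicities in the next proof is modeled on the theorem of Deligne and Laumon \cite{La}.

\begin{pr}\label{prfam}
Let $D=D(0,\rho)$ have a collar $A\subset\Omega$ such that $A\times U$ misses $Z$. If $\cG=R\pi_!(\cF|_{D\times U})$ is Zariski-constructible, then $\cF|_{D\times U}$ is lisse outside a nowhere dense Zariski closed subset.
\end{pr}

\begin{proof}
We may assume that $U$ is connected. Let $U_0\subset U$ be a dense Zariski open subset on which $\cG$ is lisse. For $y\in U_0(L)$, Proposition \ref{prdisc} applies to the restriction $\cF_y$ to the fiber, by (E1). It gives multiplicities $m_y(z)$ and a monic polynomial
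$$P_y=\prod_{z\in D(L)}(T-z)^{m_y(z)}\in\cO_L[T].$$
We show that $P_y$ depends analytically on $y$ and that $\cF$ is lisse where it does not vanish.

Fix a geometric point $y$ of $U_0$ and $\varepsilon>0$. By Proposition \ref{prdisc}.1, each point of $Z_{y^\circ}\cap D$ is the center of arbitrarily small Kummer discs for $\cF_{y^\circ}$, with radius in $|K^\times|$ and with a collar missing $Z_{y^\circ}$. Finitely many disjoint such discs, of radii $\rho_i<\varepsilon$ and with collars inside $D$, cover $Z_{y^\circ}\cap D$. A sufficiently small move of the centers changes neither the collars nor their Kummer coverings. So we may assume that the centers are $\sigma_i(y^\circ)$, for functions $\sigma_i$ on an \'etale neighborhood $U'\to U_0$ of $y$.

Put $D_i=D(\sigma_i,\rho_i)$ and let $A_i$ be the corresponding relative collars. After shrinking $U'$, we may assume that it is a connected affinoid and that the following conditions hold:

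(i) The $D_i$ are disjoint, lie in $D\times U'$ and cover the inverse image of $Z$ there. The $A_i$ lie in $D\times U'$ and miss $Z$.

(ii) The $\cH^q\cF$ are constant on a Kummer covering of $A_i$.

(iii) The sheaves $\cG_i=R\pi_!(\cF|_{D_i})$ are overconvergent.

Indeed, (i) follows from the compactness of the Berkovich spaces, and (iii) from Lemma \ref{lmbdry}. For (ii), a trivialization over $y^\circ$ is also one over $y$, as in the proof of that lemma. It extends to an \'etale neighborhood by (E1).

By (i) and (E3), the cone of $\bigoplus_i\cG_i\to\cG|_{U'}$ is constructible. Hence each $\cG_i$ is constructible, and it is lisse by (iii) and Lemma \ref{lmlisse}. Choose $b_i\in K$ with $|b_i|=\rho_i$. Let $B_i\subset D_i\cap A_i$ be a relative disc with center $\sigma_i+b_i$, small enough for the Kummer covering to split over it. By (ii), the sheaf $R\pi_!(\cF|_{B_i})$ is lisse, and so is the cone of its map to $\cG_i$. Therefore
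$$\beta_i=\beta(D_{i,y'},\cF_{y'})$$
is the same for all extensions $L'$ and all $y'\in U'(L')$.

By (i), (ii) and Proposition \ref{prdisc}.2, the polynomial $P_{y'}$ has $\beta_i$ roots in $D_{i,y'}$ for each $i$, and no others. So the degree of $P_{y'}$ is locally constant, and the coefficients of
$$P_{y'}-\prod_i(T-\sigma_i(y'))^{\beta_i}$$
have absolute value $\leqq\varepsilon$. Since $y$ and $\varepsilon$ are arbitrary and $U_0$ is connected, Lemma \ref{lmHartogs} shows that the $P_y$ are the values of a monic polynomial $P\in\cO^+(U_0)[T]$. Its coefficients are bounded, so they extend to $U$ by the Riemann extension theorem \cite{Ba1}.

It remains to show that $\cF$ is lisse near each point $x\in Z\cap(D\times U_0)$ with $P(x)\ne0$. Lift $x$ to the fiber over a geometric point $y$. Its generization of rank $1$ is a classical point $z\in Z_{y^\circ}$ which is not a root of $P_{y^\circ}$. Take $\varepsilon$ smaller than the distances from $z$ to the roots. Then the disc $D_i$ containing $z$ has $\beta_i=0$, and it is an \'etale neighborhood of $x$. By Lemma \ref{lmbeta}.3, the $\cH^q\cF$ are constant on every fiber $D_{i,y'}$.

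Let $b$ be the section $\sigma_i+b_i$. By (E1), the natural morphisms
$$\cF|_{D_i}\longleftarrow\pi^*R\pi_*(\cF|_{D_i})\longrightarrow\pi^*b^*\cF$$
are isomorphisms at the points of rank $1$. The three sheaves are overconvergent, so these morphisms are isomorphisms. Since $b$ misses $Z$, the last sheaf is lisse.
\end{proof}

\section{Holonomic sheaves are Zariski-constructible}

\begin{df}\label{dfhol}
Let $X$ be a smooth rigid variety of pure dimension $n$. A sheaf on $X$ is {\em holonomic} if, locally on $X$, it is micro supported on a closed conical subset of dimension $\leqq n$.
\end{df}

Holonomic sheaves form a thick subcategory by Lemma \ref{lmms}.2. We use three results of Bhatt and Hansen. Zariski-constructibility is \'etale local \cite[Theorem 1.7]{BH}. It is preserved by proper direct images \cite[Theorem 1.6]{BH}. On an affinoid and for $\Lambda={\mathbf F}_\ell$, the Zariski-constructible sheaves form the thick subcategory generated by the direct images of $\Lambda$ under finite morphisms \cite[Proposition 3.6]{BH}. With these, the first implication follows by the standard argument in characteristic $0$.

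\begin{pr}\label{przc}
A Zariski-constructible sheaf on $X$ is holonomic.
\end{pr}

\begin{proof}
We may assume that $X$ is affinoid and, by restriction of scalars, that $\Lambda={\mathbf F}_\ell$. A reduced affinoid $X_1$ has a resolution of singularities $g\colon X'\to X_1$ \cite{Te1}. The cone of $\Lambda\to Rg_*\Lambda$ is Zariski-constructible with support of smaller dimension. By induction on the dimension of the support, it therefore suffices to treat $\cF=Rg_*\Lambda$, for $g\colon X'\to X$ proper and $X'$ smooth. This sheaf is overconvergent by (E4).

Let $C\subset T^*X$ be the image of the kernel $C_1\subset X'\times_XT^*X$ of $g^*$. It is Zariski closed, since $g$ is proper. The canonical $1$-form of $T^*X$ pulls back to zero on the smooth locus of $C_{1,\rm red}$. By generic smoothness, it vanishes on a non-empty open subset of each component of $C$. So these components are isotropic, and $\dim C\leqq n$.

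Let $(h,f)$ be a $C$-acyclic pair. Definition \ref{dfms}.1 with $\eta=0$ says that $g$ and $h$ are transversal, so $X'\times_XW$ is smooth. Its cotangent space is the quotient of $T^*X'\oplus T^*W$ by the covectors $(g^*\xi,-h^*\xi)$. The full condition then says that $X'\times_XW\to Y$ is smooth. Condition (b) follows from (E1) and (E3).
\end{proof}

For $p>0$, the same proof gives universal local acyclicity in the sense of \cite[IV.2]{FS}. The theorem below therefore also holds if that stronger notion is used in Definition \ref{dfms}.

\begin{lm}\label{lmdesc}
Let $\cF$ be a sheaf on an affinoid $X$. Each of the following conditions implies that $\cF$ is Zariski-constructible:

{\rm (1)} $\pi_*\cF$ is Zariski-constructible for a finite morphism $\pi\colon X\to U$ of affinoids.

{\rm (2)} $\cF$ is overconvergent and $\cF_{K'}$ is Zariski-constructible for an extension $K'$.
\end{lm}

\begin{proof}
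We may assume that $\cF$ is ordinary. By noetherian induction, it suffices to show that $\cF$ is lisse on a non-empty Zariski open subset of any irreducible reduced Zariski closed subspace $Y\subset X$.

(1) Over a dense Zariski open subset $V\subset\pi(Y)$, the sheaf $\pi_*\cF$ is lisse and $\pi^{-1}(V)_{\rm red}\to V$ is finite \'etale. On $\pi^{-1}(V)$, the sheaf $\cF$ is then a direct summand of $\pi^*\pi_*\cF$, so it is lisse.

(2) Take a non-zero $g\in\cO(Y_{K'})$ such that the restriction of $\cF_{K'}$ to $Y_{K'}$ is lisse where $g\ne0$. Write $g=\sum g_i\otimes e_i$, where $(e_i)$ is a Schauder basis of a closed subspace of countable type of $K'$ \cite[2.7]{BGR} and $g_1\ne0$. Let $V\subset Y$ be the locus where $Y$ is smooth and $g_1\neq0$. For a point $v\in V$ of rank $1$ with completed residue field $H$, the image of $g$ in $H\widehat\otimes_KK'$ is non-zero. The tensor norm is multiplicative because $K$ is algebraically closed \cite[Corollaire 3.14]{Po}. So $v$ lifts to a point at which $g\ne0$.

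Let $x$ be a geometric point of $V$. The stalk $\cF_x=\cF_{x^\circ}$ is finite. On a connected affinoid \'etale neighborhood $V_1\to V$ of $x$, choose a morphism $u$ from a constant sheaf to $\cF$ which is bijective at $x$. The variety $V_{1,K'}$ is smooth and connected, and so is its Zariski open subset $\{g\ne0\}$ \cite{Co}. On this subset, $u$ is a morphism of lisse sheaves, bijective at one point and hence everywhere. Thus $u$ is bijective at all points of rank $1$ of $V_1$. By overconvergence, it is an isomorphism.
\end{proof}

\begin{thm}\label{thmmain}
Let $X$ be a smooth rigid variety of pure dimension $n$ over $K$ and let $\cF$ be a sheaf on $X$. The following conditions are equivalent:

{\rm (1)} $\cF$ is holonomic.

{\rm (2)} $\cF$ is Zariski-constructible.
\end{thm}

\begin{proof}
(2)$\Rightarrow$(1) is Proposition \ref{przc}. We prove (1)$\Rightarrow$(2) by induction on $n$, for all fields $K$ at once. The case $n=0$ follows from Lemma \ref{lmms}.3.

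Let $n\geqq1$. The question is local, so we may assume that $X$ is as in Proposition \ref{prgen} and that $\cF$ is micro supported on $C$ with $\dim C\leqq n$. Let $Z\subset X$ be any closed subset of dimension $\leqq n-1$ containing the image of $E=\bP(C)$. The sheaf $\cF$ is overconvergent, and lisse outside $Z$. By Lemma \ref{lmdesc} (2), we may extend $K$ and assume that we have a morphism $\pi\colon X\to\bB^{n-1}$ as in Proposition \ref{prgen}.

We first construct charts. We claim that, for each $x\in Z$, there are an \'etale morphism $\Omega\times U\to X$ and a disc $D\subset\Omega$ such that $x$ is in the image of $D\times U$ and the pull-backs of $Z$ and $\cF$ satisfy the hypotheses of Proposition \ref{prfam}.

Let $\partial$ be the vector field with $\partial\pi=0$ and $\partial t_n=1$. It is a bounded derivation of $\cO(X)$. So $\exp(T\partial)$ defines a flow $e\colon X\times\Omega\to X$ for a small disc $\Omega$ with center $0$. Let $y=\Spa(L,L^+)$ be a geometric point above $\pi(x)$. The points of $Z_{y^\circ}$ are classical, so $x$ lifts to a morphism $\Spa(L,L^+)\to X$ over $y$, again denoted by $x$. Pull back $Z$ and $\cF$ to $\Omega_L$ by $e(x^\circ,-)$. Choose $\rho\in|K^\times|$ such that $D=D(0,\rho)$ is good for $\bigoplus_q\cH^q\cF$, with a collar $A$ defined over $K$.

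Choose a function $\sigma$ on an \'etale neighborhood $U$ of $y$ such that the absolute value of $T_0=t_n(x)-\sigma(y)$ is less than the inner radius of $A$. The point $e(x,-T_0)$ lies above $(y,\sigma(y))$ under the \'etale morphism $(\pi,t_n)$. After refining $U$ to an affinoid \'etale neighborhood, it therefore extends to a morphism $s\colon U\to X$ over $\bB^{n-1}$ with $t_n\circ s=\sigma$. The morphism
$$\Omega\times U\to X,\qquad(T,u)\mapsto e(s(u),T)$$
is \'etale and sends $(T_0,y)$ to $x$. The inverse image of $Z$ has fibers of dimension $\leqq0$ by Proposition \ref{prgen} (1).

Translation by $T_0$ preserves $A$, so Lemma \ref{lmbdry} applies. After shrinking $U$, the collar $A\times U$ misses $Z$ and $\cG=R\pi_!(\cF|_{D\times U})$ is overconvergent. By Lemma \ref{lmpush} and Proposition \ref{prgen} (2), the sheaf $\cG$ is holonomic on $U$, which has dimension $n-1$. It is Zariski-constructible by induction. This proves the claim.

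Since Zariski-constructibility is \'etale local, it suffices to prove it for $\cF$ on each chart $D\times U$.

Assume first that $\cF$ is supported on a nowhere dense Zariski closed subset $H\subset X$. In this case we take $Z$ to contain $H$. The inverse image $H'\subset D\times U$ of $H$ misses the collar, so it is Zariski closed in $\bP^1\times U$ and finite over $U$. We have $\cG=\pi_*(\cF|_{H'})$, and $\cF|_{D\times U}$ is Zariski-constructible by Lemma \ref{lmdesc} (1). This proves the theorem in dimension $n$ for all sheaves with such a support.

In general, by Proposition \ref{prfam}, the sheaf $\cF|_{D\times U}$ is lisse outside a nowhere dense Zariski closed subset $i\colon H\to D\times U$. Let $j$ be the complementary open immersion, and consider the distinguished triangle
$$j_!j^*\cF\to\cF\to i_*i^*\cF\to$$
on $D\times U$. The first term is Zariski-constructible, hence holonomic by Proposition \ref{przc}. So the third term is holonomic, and it is Zariski-constructible by the case just treated. Hence so is $\cF$.
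\end{proof}

The bound $\dim C\leqq n$ cannot be relaxed, even if the stalks are assumed finite. The following construction imitates Wermer's sets in ${\mathbf C}^2$ \cite{We}.

\begin{ex}\label{experf}
Let $p>0$. Let $S$ be the circle with ring $K\langle t^{\pm1}\rangle$ and $\widetilde S$ the perfectoid circle with ring $K\langle t^{\pm1/p^\infty}\rangle$. Define
$$i=(t,g)\colon\widetilde S\to X=S\times\bB^1,\qquad g=\sum_{m\geqq1}p^{2m}t^{1/p^m}.$$
The morphism $i$ of diamonds is proper, because $\widetilde S\to S$ is. It is injective on geometric points. Indeed, if two systems of roots of $t$ first differ at level $m$, then the $m$-th terms of $g$ differ by at least $|p|^{2m+1}$, and the later terms by at most $|p|^{2m+2}$. So $Ri_*\Lambda$ is the constant sheaf $\Lambda_Z$ on the image $Z$. We have $\dim Z=1$, since the value of $g$ lies in $K'(t)$ at every point.

By tilting, the diamond of $\widetilde S$ is that of the circle over $K^\flat$. It is therefore cohomologically smooth over the base field \cite[Section 24]{ScD}. The constant sheaf is universally locally acyclic for a cohomologically smooth morphism, and proper direct images preserve this property \cite[IV.2]{FS}. Hence $\Lambda_Z$ is universally locally acyclic over $K$.

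If $(h,f)$ is $T^*X|_Z$-acyclic, then $W\to X\times Y$ is smooth near $h^{-1}(Z)$. So $W\times_X\widetilde S\to Y$ is cohomologically smooth, and $f$ is $h^*\Lambda_Z$-acyclic for the same reason. Thus $\Lambda_Z$ is micro supported on $T^*X|_Z$, which has dimension $3=\dim X+1$. It is not Zariski-constructible, because its restriction to the disc $t=1$ has a Cantor set as its support.
\end{ex}

Huber's constructible sheaves are holonomic only when they are lisse, by Lemmas \ref{lmlisse} and \ref{lmms}.1. Another choice of local acyclicity would not bring them all in.

\begin{ex}\label{exdisc}
Let $j\colon\bB^1\to\bA^1$ be the inclusion. Define smooth morphisms $h_1,h_2\colon\bA^1\times\bB^1\to\bA^1$ by $h_1(z,u)=z$ and $h_2(z,u)=z+u$. They have the same inverse image of $\bB^1$, so $\cF=h_1^*j_!\Lambda$ equals $h_2^*j_!\Lambda$. In any theory of singular support compatible with smooth pull-back, the singular support of $\cF$ would lie both in the span of $dz$ and in the span of $dz+du$. It would thus lie in the $0$-section, although $\cF$ is not locally constant.
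\end{ex}

We finish with singular varieties. A sheaf $\cF$ on an arbitrary rigid variety $X$ is called {\em holonomic} if $X$ is covered by affinoids $U$ with closed immersions $i\colon U\to\bB^N$ such that $i_*(\cF|_U)$ is holonomic.

\begin{cor}\label{corsix}
Let $X$ be a quasi-compact rigid variety over $K$.

{\rm 1.} A sheaf on $X$ is holonomic if and only if it is Zariski-constructible. In particular, the condition does not depend on the immersions, and a holonomic sheaf has finite stalks.

{\rm 2.} On quasi-compact varieties, holonomicity is preserved by $f^*$, $Rf^!$, $\otimes$, $R{\mathcal H}om$, Verdier duality, and $Rf_*$ for proper $f$.

{\rm 3.} A closed subset $Z\subset X$ is Zariski closed if and only if $\Lambda_Z$ is holonomic.
\end{cor}

\begin{proof}
1. Zariski-constructibility is local and can be tested after a closed immersion. So this follows from Theorem \ref{thmmain}.

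2. This follows from 1 and \cite[Theorem 1.6]{BH}.

3. By 1, the sheaf $\Lambda_Z$ is holonomic if and only if $Z$ is a finite union of Zariski locally closed subsets. Such a union is dense in its Zariski closure, and $Z$ is closed.
\end{proof}

\end{document}
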